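\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\gal}{\mathrm{Gal}}
\newcommand{\br}{\mathrm{Br}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\hur}{\mathrm{Hur}}
\newcommand{\col}{\mathrm{Col}}
\newcommand{\conf}{\mathrm{Conf}}
\newcommand{\fr}{\mathrm{Fr}}
\newcommand{\tor}{\mathrm{Tor}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sY}{\mathsf{Y}}
\numberwithin{equation}{section}

\title{Nonabelian 2-cohomology and the Brauer--Manin obstruction over global function fields}
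\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a global field of characteristic $p>n$ with at least $(2n)^{2n^4}$ constants. We show that the Brauer--Manin obstruction decides whether a nonabelian 2-cohomology class over $K$, with values in an arbitrary group of order $n$, is neutral. It is thus the only obstruction to the Hasse principle and to weak approximation for homogeneous spaces of simply connected groups with stabilizers of order $n$. By reduction to finite subgroups we obtain the same result, in large characteristic, for homogeneous spaces of reductive groups with possibly disconnected reductive stabilizers. We give applications to embedding problems.\\

{\bf Keywords:} Homogeneous spaces, nonabelian cohomology, Brauer--Manin obstruction, Hurwitz spaces.

{\bf MSC classes (2020):} 14G12, 11E72, 12F12, 55R80.
\end{abstract}

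\section{Introduction}
The existence of a rational point on a homogeneous space is largely a question about group extensions. Let $K$ be a field with absolute Galois group $\Gamma$ and let $X$ be a homogeneous space of $\mathrm{SL}_r$ with finite \'etale geometric stabilizer $F$. Springer \cite{Spr} attaches to $X$ a nonabelian 2-cohomology class, that is, an extension
\begin{equation}\label{ext}
1\to F\to\E\to\Gamma\to1,\tag{$\star$}
\end{equation}
and $X$ has a $K$-point exactly when \eqref{ext} splits. Finite stabilizers are the essential case. Over a perfect field, every nonabelian 2-cohomology class comes from a finite subgroup (cf.~\cite[Thm.~3.4]{Spr}). Lucchini Arteche proved the analogous statement for extensions of algebraic groups with finite quotient, with bounds on the order of the subgroup (cf.~\cite{LA1}). Reductions of this kind bring the arithmetic of general homogeneous spaces over number fields back to \eqref{ext} (cf.~\cite{LA2}, \cite{DLA}). They leave open the question of when \eqref{ext} splits.\\

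Over a number field, a conjecture of Colliot-Th\'el\`ene predicts that the Brauer--Manin obstruction is the only obstruction to the Hasse principle and to weak approximation for such varieties (cf.~\cite[Conj.~14.1.2]{CTS}). This was proved by Borovoi for connected or abelian stabilizers \cite{Bor96}, by Harpaz and Wittenberg for supersolvable ones \cite{HW}, and recently by Demeio for solvable ones \cite{Dem}. Over global function fields, Demarche and Harari treated connected reductive stabilizers \cite{DH}. These proofs go through abelian quotients and do not reach a general finite group. Indeed, the conjecture contains the inverse Galois problem.

Over function fields one can also count points on Hurwitz spaces, following Ellenberg, Venkatesh and Westerland \cite{EVW}. Landesman and Levy computed the stable homology of these spaces (cf.~\cite{LL1}, \cite{LL2}). Santens \cite{San} deduced Malle's conjecture, with its leading constant, for tame finite \'etale group schemes $F$ over $\Fq(t)$ with $q$ large. In doing so he related the Frobenius-fixed components of Hurwitz spaces to the Brauer group of $BF$. This is the closest work to ours. It concerns split extensions \eqref{ext}, for which the existence of a point is not in question, and in that setting it overlaps with our approximation statements.\\

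We prove the function field form of the conjecture, Hasse principle included, for arbitrary finite groups, as soon as there are enough constants:

\begin{quote}\it
Let $K$ be a global field of characteristic $p>n$ with field of constants $\Fq$, where $q\geq(2n)^{2n^4}$. Then the Brauer--Manin obstruction is the only obstruction to the Hasse principle and to weak approximation for every homogeneous space of a semisimple simply connected $K$-group with stabilizers of order $n$.
\end{quote}

\noindent The bound depends on $n$ alone. It involves neither the genus of $K$, nor the ramification of \eqref{ext}, nor the places at which one approximates. Hence a single field $K$ works for all homogeneous spaces with stabilizers of order at most $n$. This uniformity is also what allows us to pass to stabilizers of positive dimension. We do not treat small fields of constants, nor stabilizers of order divisible by $p$.\\

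The article is organized as follows.

In section \ref{sec mark}, we express the Brauer--Manin condition for \eqref{ext} as the possibility of lifting local sections to a larger extension, which we call a marking (Proposition \ref{pro descent}).

In section \ref{sec top}, which is purely topological, we compare the homology of twisted Hurwitz spaces with that of coloured configuration spaces, in a range depending only on $n$ (Theorem \ref{thm top}).

In section \ref{sec main}, we prove our main result on the splitting of extensions (Theorem \ref{thm main}). The marking provides components of a Hurwitz scheme that are defined over $\Fq$, and section \ref{sec top} shows that they have rational points.

In section \ref{sec hom}, we deduce the statement above (Theorem \ref{thm finite}). We then extend it to all homogeneous spaces of reductive groups with possibly disconnected reductive stabilizers, when $p$ is large in terms of the dimension and the number of components (Theorem \ref{thm general}).

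Finally, section \ref{sec cons} gives consequences for the Grunwald problem and for embedding problems.

\section{Extensions of the Galois group and their markings}\label{sec mark}
From now on $K$ is a global field of characteristic $p>0$ with field of constants $\Fq$. We write $K_s$ for a separable closure, $\Gamma=\gal(K_s/K)$, and $\Gamma_v$ for the absolute Galois group of the completion $K_v$. The letter $F$ denotes a finite group of order $n$ \emph{prime to $p$}. We assume $n\geq2$, our results on extensions being trivial for $n=1$.

\subsection{Sections and Brauer classes}
Consider an extension \eqref{ext} of profinite groups. We call it \emph{tame} if the outer action $\Gamma\to\mathrm{Out}(F)$ is trivial on all wild inertia groups. This is automatic when $p>n$.

For a field $L\supset K$ with absolute Galois group $\Gamma_L$, let $\E(L)$ be the set of $F$-conjugacy classes of continuous homomorphisms $\Gamma_L\to\E$ lifting $\Gamma_L\to\Gamma$. Extensions \eqref{ext} correspond to finite \'etale gerbes over $K$. In this language, $\E(L)$ is the set of isomorphism classes of $L$-points of the gerbe and $\br(\E):=H^2(\E,K_s^*)$ is its Brauer group. A class $b\in\br(\E)$ has a value $b(x)\in\br(L)$ at each $x\in\E(L)$.

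\begin{defi}
Let $B(\E)$ be the group of classes $b\in\br(\E)$ of order prime to $p$ such that
\begin{enumerate}
\item[$(i)$] for every $L$ and every $x\in\E(L)$, the class $b(x)$ is unramified at all discrete valuations of $L$ that are trivial on $K$;
\item[$(ii)$] $b$ vanishes on $\E(K_v)$ for almost all $v$.
\end{enumerate}
For a smooth geometrically integral $K$-variety $X$, define $B(X)\subset\br(X)$ in the same way, asking for $(i)$ at the generic point only. A family $(x_v)$ in $\prod_v\E(K_v)$ (resp.~$\prod_vX(K_v)$) is \emph{unobstructed} if $\sum_v\inv_v\,b(x_v)=0$ for all $b$ in $B(\E)$ (resp.~$B(X)$).
\end{defi}

If $X$ has a smooth compactification, $B(X)$ is the prime-to-$p$ part of the Brauer group of that compactification. By the reciprocity law, every family in the closure of $X(K)$ is unobstructed. For the Brauer--Manin obstruction in the language of extensions, see also \cite{PS}.

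\subsection{A central extension of $F$}
The following construction underlies the lifting invariant of branched covers (cf.~\cite{Woo}). Put $c=F\smallsetminus\{1\}$ and let $c/F$ be its set of conjugacy classes. Let $U$ be the group with generators $[g]$, for $g\in c$, and relations $[g][h][g]^{-1}=[ghg^{-1}]$. The kernel $\Lambda$ of $U\to F$ is central, and $U^{\mathrm{ab}}=\bb Z^{c/F}$. The five-term sequence in homology reads
\begin{equation}\label{eq five}
H_2(F,\bb Z)\to\Lambda\xrightarrow{\deg}\bb Z^{c/F}\to F^{\mathrm{ab}}\to0.
\end{equation}
The kernel and cokernel of $\deg$ are therefore finite and killed by $n$. Set
\[m=n^3,\qquad N=n^4,\qquad\Lambda_m=\Lambda/m\Lambda,\qquad\tilde F=U/m\Lambda.\]
The group $\tilde F$ is finite of order prime to $p$, and $[g]^N=1$ in $\tilde F$.

Let $\mu_N=\mu_N(K_s)$. The choice of a generator of $\mu_N$ identifies $U/\langle[g]^N\rangle$ with the group generated by symbols $[\iota](\zeta)$, for $\iota\in\mathrm{Hom}(\mu_N,F)$ and $\zeta\in\mu_N$, with the following relations: each $[\iota]$ is a homomorphism, $[1]$ is trivial, and conjugation by $[\iota](\zeta)$ sends $[\iota']$ to $[\mathrm{int}(\iota(\zeta))\circ\iota']$. Hence $\E$ acts on $\tilde F$. An element $e$ above $\sigma\in\Gamma$ acts by
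\begin{equation}\label{eq action}
e\cdot[\iota](\zeta)=[\mathrm{int}(e)\circ\iota\circ\sigma^{-1}](\sigma\zeta).
\end{equation}
This lifts the action on $F$ by conjugation, and an element of $F$ acts as conjugation by any of its preimages. In particular $\Lambda_m$ is a $\Gamma$-module.

\subsection{Markings}
\begin{defi}
A \emph{marking} of $\E$ is an extension $\tilde\E$ of $\Gamma$ by $\tilde F$, with an identification of extensions $\tilde\E/\Lambda_m=\E$, such that conjugation on $\tilde F$ is given by \eqref{eq action}. We denote by $\theta\in H^2(\E,\Lambda_m)$ the class of $\tilde\E\to\E$.
\end{defi}

Compare with the marked central extensions of \cite{LS}. We say that a marking is \emph{defined at the level} of a finite Galois extension $K'/K$ containing $\mu_N$ if it is pulled back from an extension $\tilde E$ of $Q=\gal(K'/K)$ by $\tilde F$. We then put $E=\tilde E/\Lambda_m$. Such a $K'$ always exists.

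\begin{lem}\label{lem unram}
Let $\tilde\E$ be a marking defined at the level of $K'$. Let $L\supset K$ be a complete discretely valued field whose inertia group $I_L$ acts trivially on $K'$. Then, for every $x\in\E(L)$, the class $x^*\theta\in H^2(L,\Lambda_m)$ is inflated from $\Gamma_L/I_L$. In particular it vanishes if $L$ is a local field.
\end{lem}

\begin{proof}
View $x$ as a map to $E$. It sends $I_L$ into $F$. Since $p\nmid n$, we have $x|_{I_L}=\iota\circ t$, where $t:I_L\to\mu_N$ is the tame character and $\iota\in\mathrm{Hom}(\mu_N,F)$. As $x$ is a homomorphism, $\mathrm{int}(x(\sigma))\circ\iota=\iota\circ\sigma$ for $\sigma\in\Gamma_L$. By \eqref{eq action}, the graph of $[\iota]\circ t$ is then a normal subgroup of $\Gamma_L\times_E\tilde E$. The quotient is an extension of $\Gamma_L/I_L$ by $\Lambda_m$ whose class inflates to $x^*\theta$.
\end{proof}

\begin{pro}\label{pro descent}
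If $(x_v)\in\prod_v\E(K_v)$ is unobstructed, there is a marking $\tilde\E$ such that every $x_v$ lifts to $\tilde\E(K_v)$.
\end{pro}

\begin{proof}
Choose a continuous set-theoretic section $\sigma\mapsto e_\sigma$ of \eqref{ext} and locally constant lifts $f_{\sigma,\tau}\in\tilde F$ of $e_\sigma e_\tau e_{\sigma\tau}^{-1}$. The elements $e_\sigma(f_{\tau,\upsilon})f_{\sigma,\tau\upsilon}(f_{\sigma,\tau}f_{\sigma\tau,\upsilon})^{-1}$ lie in $\Lambda_m$ and form the usual obstruction 3-cocycle. Since $K$ has cohomological dimension 2, we may correct $f$ by a cochain in $\Lambda_m$ so that this cocycle is trivial. Then $f$ is the factor system of a marking. Multiplying $f$ by a 2-cocycle in $\Lambda_m$, we can add to $\theta$ the inflation of any class in $H^2(K,\Lambda_m)$.

By Lemma \ref{lem unram}, the class $x_v^*\theta$ vanishes for almost all $v$, and $\chi_*\theta\in B(\E)$ for every $\chi\in\mathrm{Hom}_\Gamma(\Lambda_m,K_s^*)$. Thus $\sum_v\inv_v\,\chi_*(x_v^*\theta)=0$ for all $\chi$. The Poitou--Tate sequence (cf.~\cite[\S8.6]{NSW})
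\[H^2(K,\Lambda_m)\to\bigoplus_vH^2(K_v,\Lambda_m)\to\mathrm{Hom}_\Gamma(\Lambda_m,K_s^*)^\vee\]
shows that $(x_v^*\theta)$ comes from a global class. After subtracting it from $\theta$, all the $x_v^*\theta$ vanish.
\end{proof}

\section{Homology of twisted Hurwitz spaces}\label{sec top}
In this section, homology of spaces has rational coefficients.

\subsection{The comparison theorem}
Fix an extension of finite groups $1\to F\to E\to Q\to1$, a compact connected oriented surface $\Sigma$ with nonempty boundary, and a principal $Q$-covering $\Sigma'\to\Sigma$. A \emph{lift} over a subset of $\Sigma$ is a principal $E$-covering $P$ with an isomorphism of $P/F$ with the restriction of $\Sigma'$. Fix a lift $P_0$ over $\partial\Sigma$, a base point $*\in\partial\Sigma$ and a point of $P_0$ above it. Let $\pi\subset Q$ be the monodromy group of $\Sigma'$.

The automorphisms of a lift at a point form a group isomorphic to $F$, whose set of nontrivial conjugacy classes does not depend on the lift. These sets form a covering $\cl L\to\Sigma$ with fibre $c/F$ at $*$. Let $\cl O=\pi_0(\cl L)$. This is the set of $\pi$-orbits in $c/F$, and we also view each $O\in\cl O$ as a subset of $c$.

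Let $\hur$ be the space of triples $(D,P,\varphi)$, where $D$ is a finite subset of the interior of $\Sigma$, $P$ is a lift over $\Sigma\smallsetminus D$ with nontrivial monodromy around each point of $D$, and $\varphi:P|_{\partial\Sigma}\cong P_0$. Let $\col$ be the space of finite subsets $D$ equipped with a section of $\cl L$ over $D$. Both are coverings of the configuration space of $\Sigma$, and local monodromy gives a map $\hur\to\col$. Counting the labels in each component of $\cl L$ defines a \emph{multidegree} $\delta\in\bb N^{\cl O}$. The part $\col_\delta$ of multidegree $\delta$ is connected, being the image of a product of connected surfaces with a subset of codimension 2 removed.

A word in $c$ with product 1 defines a branched $F$-covering of a disc, trivialized on the boundary. We call it a \emph{cluster}. Given $(D,P,\varphi)$ and a point of $P$ above $y\notin D$, a cluster can be inserted near $y$ without changing anything outside a small disc. It can then be dragged along any path in $\Sigma\smallsetminus D$. Insertion near $*$ makes clusters act on $\pi_0(\hur)$. Put
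\[u_g=[g]^n,\qquad u=\prod_{g\in c}u_g,\qquad\Pi=\pi_0(\hur)[u^{-1}].\]
Multidegree extends to a map $\Pi\to\bb Z^{\cl O}$. The group $E$ acts on $\Lambda$ through $Q$, and we write $\Lambda_\pi$ for the coinvariants under $\pi$.

\begin{thm}\label{thm top}
With the notations above:
\begin{enumerate}
\item Let $Z$ be a component of $\hur$ of multidegree $\delta$. If $\delta_O\geq n^3(i+n)$ for all $O\in\cl O$, then $H_i(Z)\to H_i(\col_\delta)$ is an isomorphism.
\item Insertion of clusters induces a transitive action of $\Lambda_\pi$ on the nonempty set $\Pi$. The map $\pi_0(\hur)\to\Pi$ is bijective in each multidegree $\delta$ with $\delta_O\geq n^4$ for all $O$.
\item The sum of the Betti numbers of the part of $\hur$ with $|D|=d$ is at most $(2n)^{d+s}$, where $s=\dim H_1(\Sigma)$.
\end{enumerate}
\end{thm}

\begin{rem}
Landesman and Levy prove stability and comparison theorems of the type of part 1 for general ``bijective Hurwitz modules'' (cf.~\cite[\S1.4]{LL2}). We give a direct proof of the version we need, with an explicit range, starting from their result for the disc. The use of chain algebras follows \cite{RW}, and Lemma \ref{lem koszul} adapts the Koszul complex argument of \cite[\S3]{LL1}. Allowing all nontrivial local monodromies shortens the proof, thanks to Lemma \ref{lem support}.
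\end{rem}

\subsection{Cutting the surface}\label{sec cut}
Let $\bb A$ be the space of branched principal $F$-coverings of rectangles $[0,t]\times[0,1]$, $t\geq0$, with nontrivial local monodromies and a trivialization along the bottom edge. Juxtaposition makes it a topological monoid. We call the number of branch points the \emph{weight}. The part of weight $w$ is the homotopy quotient of $c^w$ by the braid group $B_w$, and $\pi_0(\bb A)$ is the monoid generated by the $[g]$ with relations $[g][h]=[ghg^{-1}][g]$. Since a cluster can be dragged past other points, the $u_g$ are central in $H_*(\bb A)$. Moreover $\pi_0(\bb A)[u^{-1}]=U$. Put $R=H_0(\bb A)$ and let $\cl P=\bb Q[u_g:g\in c]$ be the polynomial ring in $n-1$ variables, which maps to the centre of $R$.

Choose an open arc $I\subset\partial\Sigma$ with endpoint $*$. Let $\Sigma_t$ be $\Sigma$ with a rectangle of length $t$ glued along $I$, its bottom edge starting at $*$. Define $\bb M$ like $\hur$, but on the surfaces $\Sigma_t$ and with $\varphi$ given only over $\partial\Sigma\smallsetminus I$. Gluing rectangles makes $\bb A$ act on $\bb M$. The obstruction to extending $\varphi$ to the whole boundary is a locally constant map $\partial:\bb M\to F$ with $\partial([g]z)=g\,\partial(z)$, and $\hur\simeq\partial^{-1}(1)$.

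Keeping only the labelled configurations, we get a monoid $\bb A'$ acting on $\bb M'\simeq\col$, and compatible maps $\bb A\to\bb A'$, $\bb M\to\bb M'$. Here $\pi_0(\bb A')[u^{-1}]=\bb Z^{c/F}$. The constructions below apply equally to the primed objects, with labels in $c/F$, trivial conjugation and no holonomy.

Choose $s$ disjoint arcs with endpoints on $\partial\Sigma\smallsetminus\bar I$ that cut $\Sigma$ into a disc $\Delta$. Let $\bb M^k\subset\bb M$ be the locus where exactly $k$ points lie on the cuts. It is a submanifold of codimension $k$ with trivialized normal bundle. The open sets $\bb M^{\leq k}$ are stable under $\bb A$, so the Thom isomorphism gives a spectral sequence of $H_*(\bb A)$-modules
\begin{equation}\label{eq ss}
E^1_{k,j}=H_j(\bb M^k)\Rightarrow H_{k+j}(\bb M).
\end{equation}

Consider a thin band around a cut containing $k$ points. A lift over the punctured band, identified with $P_0$ at both ends, is described by a tuple $(g_1,\dots,g_k;h)\in c^k\times F$: the local monodromies and the holonomy from one end to the other, all read along one side. Pushing the $i$-th point out of the band, to one side or the other, gives the tuples
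\begin{gather*}
(g_1,\dots,g_{i-1},g_{i+1},\dots,g_k;h),\\
(g_1,\dots,g_{i-1},g_ig_{i+1}g_i^{-1},\dots,g_ig_kg_i^{-1};g_ih).
\end{gather*}
These are the face maps of a cube complex $\sY$. Put $\sX=\sY^s$ and let $\sX_k$ be its set of $k$-cubes. The complement of the bands and of a collar of $\partial\Sigma\smallsetminus I$ is a disc attached along a single arc. Hence
\[\bb M^k\simeq\bb A\times\sX_k\]
as $\bb A$-spaces. We draw three consequences.

\begin{enumerate}
\item[(a)] The bottom row $\cl K=E^1_{*,0}$ is a complex of free $R$-modules, and $E^1=H_*(\bb A)\otimes_R\cl K$ as complexes.
\item[(b)] The sets $\pi_0(\bb M^k)[u^{-1}]$ are the sets of cubes of a principal $U$-covering $\tilde\sX\to\sX$. Its cellular chain complex is $\cl K[u^{-1}]$, and $\pi_0(\tilde\sX)=\pi_0(\bb M)[u^{-1}]$.
\item[(c)] Let $A$ and $M$ be the singular chains of $\bb A$ and $\bb M$. Then $M$ has a filtration whose $k$-th quotient is quasi-isomorphic to a free $A$-module on generators of degree $k$ and weight $k$. Thus $H_k(\bb Q\otimes^{\bb L}_AM)$ is concentrated in weight $k$.
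\end{enumerate}
We also recall the following fact (cf.~\cite{RW}).
\begin{enumerate}
\item[(d)] $\tor^A_k(\bb Q,\bb Q)$ is concentrated in weight $k$.
\end{enumerate}
Indeed, in weight $w>0$ the bar complex is, up to a shift by one, the total cofibre of the cube $J\mapsto C_*(B_J,\bb Q[c^w])$. Here $J$ runs over the subsets of the $w-1$ standard generators of $B_w$ and $B_J$ is the subgroup generated by $J$. The Salvetti complex of $B_J$ has one cell of dimension $|J'|$ for each $J'\subset J$. Only the cell of dimension $w-1$ survives in the total cofibre.

\subsection{The stable homology}
The group $H_*(\bb M)[u^{-1}]$ is a direct sum indexed by $\pi_0(\tilde\sX)$, and similarly for $\bb M'$.

\begin{pro}\label{pro stable}
Each summand of $H_*(\bb M)[u^{-1}]$ maps isomorphically onto the corresponding summand of $H_*(\bb M')[u^{-1}]$.
\end{pro}

\begin{proof}
We use two known results. The first is \cite[Thm.~1.4.2]{LL1}: for fixed $i$, a component of $\bb A$ parametrizing connected coverings, with sufficiently many branch points in each class, has the same $H_i$ as its image in $\bb A'$. Applied to the powers of $u$, it shows that the summand $\cl H$ of $H_*(\bb A)[u^{-1}]$ indexed by $1\in U$ maps isomorphically onto its primed analogue.

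The second is \cite[Thm.~4.2]{EG}: the rational cohomology of a finite rack is the tensor algebra on the functions on its set of orbits. The quotient of $\sY$ by the free right action of $F$ on the coordinate $h$ is the rack space of $c$. So the result says that $\sY/F\to\sY'$ is a rational homology equivalence.

Now $\sY$ is a monoid under $(\mathbf g;h)(\mathbf g';h')=(\mathbf g,h\mathbf g'h^{-1};hh')$, and it is connected because $c$ generates $F$. The group $F$ acts on it through multiplication by vertices, hence trivially on homology. The complex $\sY'$ is also a connected monoid. It follows that $\sX\to\sX'$ is a rational homology equivalence of connected $H$-spaces of finite type, and thus an isomorphism on rational homotopy groups.

A component $\tilde\sX_z$ of $\tilde\sX$ and the corresponding component $\tilde\sX'_{z'}$ are again $H$-spaces. Their fundamental groups are the kernels of $\pi_1(\sX)\to U$ and $\pi_1(\sX')\to\bb Z^{c/F}$. Since $U\to\bb Z^{c/F}$ has finite kernel by \eqref{eq five}, the map $\tilde\sX_z\to\tilde\sX'_{z'}$ is an isomorphism on rational homotopy groups, hence on rational homology.

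Finally, $H_*(\bb A)[u^{-1}]=\cl H\otimes\bb Q[U]$ as a right $\bb Q[U]$-module. By (a) and (b), after inverting $u$, the $z$-summand of the $E^2$ page of \eqref{eq ss} is $\cl H\otimes H_*(\tilde\sX_z)$. We conclude by comparison of spectral sequences.
\end{proof}

\subsection{The stable range}
The next two lemmas hold, with the same proofs, for $\bb M'$.

\begin{lem}\label{lem support}
Let $\mathfrak p$ be a prime ideal of $\cl P$ with $H_*(\bb M)_{\mathfrak p}\neq0$. If the set $c_0=\{g\in c:u_g\notin\mathfrak p\}$ meets every $O\in\cl O$, then $c_0=c$.
\end{lem}

\begin{proof}
Trivialize $\cl L$ over $\Delta$. Crossing a cut $\alpha$ induces a permutation $\gamma$ of $c/F$, and these permutations generate the monodromy of $\cl L$. For $\mathfrak c\in c/F$ and $j\geq1$, put $p_{\mathfrak c,j}=\sum_{g\in\mathfrak c}u_g^j$. We claim that $p_{\mathfrak c,j}-p_{\gamma\mathfrak c,j}$ acts on $\cl K$ by a null-homotopic map.

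Near one endpoint of $\alpha$, insert a row of $jn$ points parallel to $\partial\Sigma$, all with the same monodromy. Sum over all monodromies in the class that reads $\mathfrak c$ on the left of $\alpha$ and $\gamma\mathfrak c$ on its right. Placing $t$ of the points on the left and the others on the right defines a chain map $f_t:\cl K\to\cl K$. Placing the $t$-th point on $\alpha$ defines a map $h_t$ of degree 1. This insertion commutes with the face maps of the old points, and the two faces of the new point give $f_t$ and $f_{t-1}$. Ordering the new point first, we get $dh_t+h_td=\pm(f_t-f_{t-1})$. So $f_{jn}$ and $f_0$ are homotopic. For these two maps the inserted row is a cluster lying in $\Delta$. Dragging it to $*$ inside $\Delta$ only permutes the terms of the sum. Thus $f_{jn}=p_{\mathfrak c,j}$ and $f_0=p_{\gamma\mathfrak c,j}$, which proves the claim.

If $p_{\mathfrak c,j}-p_{\gamma\mathfrak c,j}\notin\mathfrak p$, then $\cl K_{\mathfrak p}$ is acyclic. Being a bounded below complex of free $R_{\mathfrak p}$-modules, it is contractible, and (a) gives $H_*(\bb M)_{\mathfrak p}=0$. Therefore $p_{\mathfrak c,j}\equiv p_{\gamma\mathfrak c,j}\bmod\mathfrak p$ for all $j$. By Newton's identities, $c_0$ meets $\mathfrak c$ if and only if it meets $\gamma\mathfrak c$. It follows that $c_0$ meets every nontrivial conjugacy class. By Jordan's lemma, it generates $F$.

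For $g\in c_0$, the element $[g]$ is invertible in the nonzero ring $R_{\mathfrak p}$. There we have $u_{ghg^{-1}}=[g]u_h[g]^{-1}=u_h$, so $u_{ghg^{-1}}-u_h\in\mathfrak p$. Thus $c_0$ is stable under conjugation by $c_0$, hence by $F$, and $c_0=c$.
\end{proof}

We now make $\cl P$ act on chains. Choose $n-1$ disjoint small half-discs along $\partial\Sigma\smallsetminus\bar I$ next to $*$, indexed by $c$. Let $\sigma_g:\bb M\to\bb M$ push the configuration away from the boundary inside the half-disc indexed by $g$, and insert the cluster $u_g$ in the free space. These maps have disjoint supports. So they commute strictly with each other and with the action of $\bb A$. Moreover $\sigma_g$ is homotopic to multiplication by $u_g$. Through the $\sigma_g$, the chains $M$ form a complex of multigraded $\cl P$-modules. The Koszul complex $\bar M=M\otimes^{\bb L}_{\cl P}\bb Q$ is then an $A$-module.

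\begin{lem}\label{lem koszul}
$H_i(\bar M)$ is concentrated in weights $\leq n^3(i+1)$.
\end{lem}

\begin{proof}
The exterior degree filters $\bar M$ in $n$ steps. The $j$-th quotient is a sum of copies of $M$, shifted by $j$ in degree and by $jn$ in weight. By (c), the group $H_i(\bb Q\otimes_A^{\bb L}\bar M)$ has weights $\leq ni$.

Multiplication by a point of $\bb A$ representing $u_g$, minus $\sigma_g$, preserves this filtration and is zero on the homology of the quotients. Its $n$-th power thus kills $H_*(\bar M)$. As $\sigma_g$ kills Koszul homology, $[g]^{n^2}$ kills $H_*(\bar M)$. A word of length greater than $(n-1)(n^2-1)$ contains some letter $g$ at least $n^2$ times, and is then divisible by $[g]^{n^2}$ in $\pi_0(\bb A)$. In particular, all elements of $R$ of weight $>n^3-2$ kill $H_*(\bar M)$.

We argue by induction on $i$, with the spectral sequence
\[\tor^A_k(\bb Q,H_l(\bar M))\Rightarrow H_{k+l}(\bb Q\otimes^{\bb L}_A\bar M).\]
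The term $\bb Q\otimes_RH_i(\bar M)$ receives differentials from $\tor^A_{j+1}(\bb Q,H_{i-j}(\bar M))$, for $j\geq1$. By (d) and induction, these groups have weights $\leq n^3(i-j+1)+j+1\leq n^3i+2$. What survives has weights $\leq ni$. Hence the $R$-module $H_i(\bar M)$ is generated in weights $\leq n^3i+2$, and it vanishes in weights $>n^3(i+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm top}]
Let $\cl F\to M$ be a minimal multigraded free resolution over $\cl P$. By Lemma \ref{lem koszul}, $\cl F_j$ is generated in weights $\leq n^3(j+1)$. For $O\in\cl O$, let $\check C_O$ be the \v Cech complex of $\mathrm{Spec}\,\bb Q[u_g:g\in O]\smallsetminus\{0\}$ for its standard covering, and put $\check C=\bigotimes_O\check C_O$. This is a complex of flat $\cl P$-modules, in cohomological degrees between $0$ and $n-2$. By the cohomology of projective spaces, $\cl P\to\check C$ is a quasi-isomorphism in multidegrees with nonnegative entries. If $\delta_O\geq n^3(i+n)$ for all $O$, then $\cl F_j\to\check C\otimes\cl F_j$ is therefore a quasi-isomorphism in multidegree $\delta$ for all $j\leq i+n-1$. Hence
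\[H_i(\cl F)_\delta\cong H_i(\check C\otimes\cl F)_\delta.\]
Each term of $\check C$ is a sum of localizations $\cl P[1/f]$, where the monomial $f$ involves a variable from each $O$. By Lemma \ref{lem support}, $u$ acts invertibly on $H_*(\bb M)[1/f]$. So $\check C\otimes\cl F$ is quasi-isomorphic to $\check C\otimes\cl F[u^{-1}]$, hence to $\cl F[u^{-1}]$. We obtain
\begin{equation}\label{eq range}
H_i(\bb M)_\delta\xrightarrow{\sim}H_i(\bb M)[u^{-1}]_\delta\quad\text{if }\delta_O\geq n^3(i+n)\text{ for all }O,
\end{equation}
and likewise for $\bb M'$. For $i=0$ this gives the bijection in part 2. Thus \eqref{eq range} holds component by component, and part 1 follows from Proposition \ref{pro stable}.

Since $\sX$ is connected, $U$ acts transitively on $\pi_0(\bb M)[u^{-1}]$ by (b). So $\Pi=\partial^{-1}(1)$ is nonempty and $\Lambda$ acts transitively on it. Every element of $\Lambda$ is a cluster $w$ times a power of $u$. Dragging $w$ around a loop of $\Sigma$ replaces it by its image under an element of $E$ that lifts the monodromy of the loop. As $u$ is $E$-invariant, the action factors through $\Lambda_\pi$. This proves part 2.

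Finally, the total Betti number of $\bb A$ in weight $w$ is at most $(2n)^w$, by the Salvetti complex, and $|\sX_k|\leq\binom{k+s-1}{k}n^{k+s}$. Part 3 follows from \eqref{eq ss} and the identity $\sum_k\binom{k+s-1}{k}2^{-k}=2^s$.
\end{proof}

\section{Splitting of extensions}\label{sec main}

\begin{thm}\label{thm main}
Let \eqref{ext} be a tame extension whose kernel has order $n$ prime to $p$, and assume that $q\geq(2n)^{2n^4}$. Let $(x_v)\in\prod_v\E(K_v)$ be an unobstructed family or, more generally, a family that lifts to some marking. Then, for every finite set of places $S$, there exists $x\in\E(K)$ whose image in $\E(K_v)$ is $x_v$ for all $v\in S$. In particular, \eqref{ext} splits.
\end{thm}

\begin{proof}
By Proposition \ref{pro descent}, we may fix a marking $\tilde\E$ and lifts $\tilde x_v$ of the $x_v$.

\paragraph*{Step 1: reduction to a tame finite level.}
Let $\Gamma^w\subset\Gamma$ be the closed normal subgroup generated by the wild inertia groups. It fixes $\bar{\bb F}_q$, so it has cohomological dimension $\leq1$, and it has no nontrivial finite quotient of order prime to $p$. By \eqref{eq action} and tameness, its outer action on $\tilde F$ is trivial. The centralizer of $\tilde F$ in the preimage of $\Gamma^w$ is therefore a central extension of $\Gamma^w$ by the centre of $\tilde F$, and it has exactly one splitting. By uniqueness, the image of this splitting is normal in $\tilde\E$. Thus $\tilde\E$ is pulled back from $\Gamma/\Gamma^w$. It is then defined at the level of a tamely ramified extension $K_0/K$, by a finite group $\tilde E_0$.

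Enlarge $S$ so that it has at least three elements and contains the places ramified in $K_0$. For $v\in S$, the map $\tilde x_v:\Gamma_v\to\tilde E_0$ sends wild inertia into $\tilde F$, hence kills it. Adjoin to $K_0$ roots of unity, and roots of uniformizers $\varpi_v\in K$ for $v\in S$, of sufficiently divisible order prime to $p$. We get a tame Galois extension $K'/K$ over whose completions these $\tilde x_v$ become trivial. At each place outside $S$ that ramifies in $K'$, replace $\tilde x_v$ by an unramified lift $\Gamma_v\to\tilde E_0$, and add this place to $S$. After enlarging the constants of $K'$, these new $\tilde x_v$ also become trivial over the completions of $K'$.

Let $Q,E,\tilde E$ be the groups at the level of $K'$. Let $C'\to C$ be the $Q$-cover of smooth projective curves given by $K'/K$. Put $V=C\smallsetminus S$ and let $S'$ be the reduced preimage of $S$. For $v\in S$, the $\tilde E$-torsor over $K_v$ defined by $\tilde x_v$ is a trivial $\tilde F$-torsor over $K'\otimes_KK_v$. By reduction we get an $\tilde F$-torsor $\tilde P_0$ over $S'$, with an action of $\tilde E$ extending that of $\tilde F$ and lifting that of $Q$. Put $P_0=\tilde P_0/\Lambda_m$.

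It now suffices to find an $E$-equivariant $F$-torsor $P$ over a $Q$-stable neighbourhood of $S'$ in $C'$, with an equivariant isomorphism $P|_{S'}\cong P_0$. Indeed, the generic fibre of $P$ is an $E$-torsor over $K$ lifting $K'/K$, and it is isomorphic to $x_v$ at each $v\in S$ by Hensel's lemma.

\paragraph*{Step 2: Hurwitz schemes.}
Let $W$ be the ring of Witt vectors of $\Fq$. Lift $C$ to a smooth projective $W$-curve and $S$ to a divisor \'etale over $W$. The tame cover $C'$ lifts, with its $Q$-action, to a smooth projective $W$-curve that is \'etale over $V$, and $S'$ lifts to a divisor \'etale over $W$ (cf.~\cite[XIII, \S2]{SGA1}, \cite[\S4]{GM}). The torsors $P_0$ and $\tilde P_0$ lift uniquely. We keep the same letters for all these lifts.

Let $\conf_d$ be the $W$-scheme of \'etale divisors $D$ of degree $d$ in $V$, and write $D'$ for the preimage of $D$ in $C'$. Consider the pairs $(P,\varphi)$ where $P$ is an $F$-torsor over $C'\smallsetminus D'$ and $\varphi:P|_{S'}\cong P_0$. They have no nontrivial automorphisms. Since $p\nmid n$, they are parametrized by a finite \'etale $\conf_d$-scheme (cf.~\cite[XIII, 2.9]{SGA1}). The group $E$ acts on this scheme by transport of structure. The fixed points are the pairs for which the action of $E$ on $P_0$ extends to $P$. Let $\mathsf H_d$ be the open and closed subscheme of fixed points at which $P$ is ramified at every point of $D'$. By step 1, we must show that $\mathsf H_d(\Fq)\neq\emptyset$ for some $d$.

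The inertia of $P$ at a point of $D'$ is a conjugacy class of nontrivial homomorphisms $\mu_N\to F$, and it is locally constant in families by Abhyankar's lemma. The $Q$-set of these classes defines a finite \'etale cover $\cl L\to V$. We get finite \'etale maps $\mathsf H_d\to\mathsf{Col}_d\to\conf_d$, where $\mathsf{Col}_d$ parametrizes divisors $D$ with a section of $\cl L$ over $D$.

Fix an embedding $W(\bar{\bb F}_q)\subset\bb C$ and a prime $\ell\neq p$. For any finite \'etale $\conf_d$-scheme $T$ there is a functorial isomorphism
\[H^*(T_{\bar{\bb F}_q},\bb Q_\ell)\cong H^*(T(\bb C),\bb Q_\ell).\]
The proof is that of \cite[Prop.~7.7]{EVW}. The ordered configuration space of $V$ has a smooth compactification over $W(\bar{\bb F}_q)$ with relative normal crossings boundary. One may take the fibre at $(C,S)$ of the map that forgets $d$ points between moduli spaces of stable pointed curves. Finite \'etale covers are tame along this boundary, whose generic points have characteristic zero. Their cohomology is thus invariant under specialization, and one concludes by taking invariants under the symmetric group.

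Let $\Sigma$ be $C(\bb C)$ minus small open discs around $S$. The torsor $P_0$ extends equivariantly over the preimages of these discs, and so gives a lift over $\partial\Sigma$. By Riemann's existence theorem, $\coprod_d\mathsf H_d(\bb C)\to\coprod_d\mathsf{Col}_d(\bb C)$ is homotopy equivalent to the map $\hur\to\col$ of section \ref{sec top}. Here $\mathrm{Hom}(\mu_N,F)$ is identified with $F$ through the generator of $\mu_N$ that equals $e^{2i\pi/N}$ at the base point of $\Sigma'$. In particular, the Frobenius $\fr$ acts compatibly on $\pi_0(\hur)$ and on $\cl O=\pi_0(\cl L_{\bar{\bb F}_q})$.

\paragraph*{Step 3: the lifting invariant.}
View $\Lambda_m$ as a locally constant sheaf on $V$ and let $j:V\to C$ be the inclusion. Let $(D,P,\varphi)$ be a point of $\mathsf H_d$ with values in a $W$-scheme $T$. On the \'etale site of $C_T$, consider the stack of lifts of $P$ to an $\tilde E$-equivariant $\tilde F$-torsor whose inertia along $D'$ is of the form $[\iota]$, together with a lift of $\varphi$ to an equivariant isomorphism with $\tilde P_0$. The condition on inertia is compatible with the action of $\tilde E$, by \eqref{eq action}.

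This stack is a gerbe with band $j_!\Lambda_m$. Over $V\smallsetminus D$ this is clear. Near a point of $D$, the torsor $P$ is induced from a Kummer torsor through some $\iota$, so $[\iota]$ provides a lift. Two lifts with this inertia differ by a $\Lambda_m$-torsor that is unramified along $D$. Over the strict henselization at a point of $S$, the torsor $\tilde P_0$ provides a lift, which is unique up to unique isomorphism.

The class of this gerbe in $H^2(C_T,j_!\Lambda_m)$ defines a $W$-morphism from $\mathsf H_d$ to the finite \'etale group scheme with geometric fibre $J=H^2_c(V_{\bar{\bb F}_q},\Lambda_m)$. We obtain an $\fr$-equivariant map
\[\lambda:\pi_0(\hur)\to J.\]
On the complex fibre, Poincar\'e duality gives $J=H^2(\Sigma,\partial\Sigma;\Lambda_m)=\Lambda_\pi/m\Lambda_\pi$. Inserting a cluster $(g_1,\dots,g_k)$ changes the gerbe only in a small disc. The local lift over that disc has monodromy $w=[g_1]\cdots[g_k]\in\Lambda_m$ around its boundary. Hence, with the appropriate sign in the duality, $\lambda(wz)=\lambda(z)+w$. So $\lambda$ extends to a $\Lambda_\pi$-equivariant map $\Pi\to J$.

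\paragraph*{Step 4: components defined over $\Fq$.}
Taking coinvariants in \eqref{eq five}, we see that $\deg:\Lambda_\pi\to\bb Z^{\cl O}$ has cokernel killed by $n$ and kernel killed by $n^2$. This kernel is then the torsion subgroup of $\Lambda_\pi$, and it meets $m\Lambda_\pi$ trivially. So $\Lambda_\pi$ embeds in $\bb Z^{\cl O}\times J$. By Theorem \ref{thm top}(2), the map $(\deg,\lambda)$ identifies $\Pi$ with a coset of $\Lambda_\pi$ in $\bb Z^{\cl O}\times J$.

The Frobenius acts on $\bb Z^{\cl O}\times J$ by a group automorphism. It preserves the subset $\Pi^+\subset\Pi$ where all the entries of the multidegree are $\geq n^4$, since $\Pi^+$ is the set of geometric components with such multidegrees. Every element of $\Lambda_\pi$ is a difference of two elements of $\Pi^+$. Therefore $\fr$ preserves $\Lambda_\pi$ and $\Pi$.

Since $\Lambda_\pi\to J$ is onto, there is $z\in\Pi$ with $\lambda(z)=0$. Then $\fr(z)-z=m\alpha$ for some $\alpha\in\Lambda_\pi$. The entries of $\deg z$ are thus constant modulo $m$ along the orbits of $\fr$ in $\cl O$. Write $\deg z=\delta+m\varepsilon$ with $\delta$ invariant under $\fr$. Choose $\beta\in\Lambda_\pi$ with $\deg\beta=n\varepsilon$, and put $z_0=z-n^2\beta$. Then $\deg z_0=\delta$ and
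\[\fr(z_0)-z_0=n^2\bigl(n\alpha-\fr(\beta)+\beta\bigr).\]
The element in parentheses has multidegree zero, so it is killed by $n^2$. Hence $z_0$ is fixed by $\fr$. For the same reason, if $\deg\beta'=(n,\dots,n)$, then $n^2\beta'$ is fixed by $\fr$.

For large $k$, the element $z_0+kn^2\beta'$ lies in $\Pi^+$. It corresponds to a smooth geometrically connected $\Fq$-scheme $Z_k$, open and closed in the special fibre of some $\mathsf H_d$. Its multidegree is $\delta_k=\delta+kn^3(1,\dots,1)$, and its dimension is $d=kn^3r+O(1)$, where $r=|\cl O|\leq n-1$.

\paragraph*{Step 5: counting points.}
Let $\mathsf{Col}_{\delta_k}$ be the image of $Z_k$ in $\mathsf{Col}_d$. By Theorem \ref{thm top}(1), the map $Z_k\to\mathsf{Col}_{\delta_k}$ is an isomorphism on $H^i$ for $i\leq k-O(1)$. For a smooth $\Fq$-variety of dimension $d$, the trace formula expresses the number of points, divided by $q^d$, as the alternating sum of the traces of the arithmetic Frobenius on the groups $H^i$. By Deligne's theorem, the eigenvalues on $H^i$ have absolute value at most $q^{-i/2}$. The Betti numbers of $\mathsf{Col}_{\delta_k}$ are at most those of its finite cover $Z_k$. So Theorem \ref{thm top}(3) gives
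\[q^{-d}\bigl|\#Z_k(\Fq)-\#\mathsf{Col}_{\delta_k}(\Fq)\bigr|=O\bigl((2n)^{kn^3r}q^{-k/2}\bigr).\]
The implied constant is independent of $k$. Since $q\geq(2n)^{2n^4}$ and $r<n$, the right-hand side tends to 0.

It remains to see that $q^{-d}\#\mathsf{Col}_{\delta_k}(\Fq)$ has a positive limit. Let $\cl L_a$ be the connected components of $\cl L_{\Fq}$, and let $f_a$ be the degree over $\Fq$ of the field of constants of $\cl L_a$. To a closed point $y\in\cl L_a$ attach the monomial $t_y=t_a^{\deg y/f_a}$. An $\Fq$-point of $\coprod_d\mathsf{Col}_d$ is a finite set of closed points $v\in V$, with a point $y\in\cl L$ of the same degree above each of them. The generating series of these points by multidegree is therefore
\[\Phi(t)=\prod_{v\in V}\Bigl(1+\sum_{y|v,\ \deg y=\deg v}t_y\Bigr).\]
Let $\zeta_a(t_a)=\prod_{y\in\cl L_a}(1-t_y)^{-1}$ be the zeta function of $\cl L_a$, and let $t^0$ be the point with coordinates $t_a=q^{-f_a}$. The Euler factor at $v$ of $\Phi/\prod_a\zeta_a$ is a polynomial with constant term 1. It is positive at $t^0$, and the absolute values of its other terms at $t^0$ add up to $O(q^{-2\deg v})$. Moreover, as $\cl L_a$ is an affine curve, $(1-q^{f_a}t_a)\zeta_a(t_a)$ is a polynomial that is positive at $t^0$. Hence
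\[\Phi(t)=\Psi(t)\prod_a(1-q^{f_a}t_a)^{-1},\]
where the series $\Psi$ converges absolutely at $t^0$ and $\Psi(t^0)>0$. The numbers $q^{-d}\#\mathsf{Col}_{\delta_k}(\Fq)$ are partial sums of $\Psi(t^0)$ over boxes all of whose sides tend to infinity. They thus converge to $\Psi(t^0)$. So $Z_k(\Fq)\neq\emptyset$ for large $k$, which concludes the proof.
\end{proof}

\section{Homogeneous spaces}\label{sec hom}
We say that a smooth geometrically integral $K$-variety $X$ satisfies (BM) if the closure of $X(K)$ in $\prod_vX(K_v)$ is the set of unobstructed families. For $X$ a homogeneous space of $G$, the quotient stack $\cl X=[X/G]$ is the gerbe representing its Springer class.

\begin{lem}\label{lem gerbe}
Let $G$ be the product of a semisimple simply connected $K$-group and a quasi-trivial torus, and let $X$ be a homogeneous space of $G$ with smooth stabilizers. Let $S$ be a finite set of places and $x_v\in X(K_v)$ for $v\in S$. Assume that some object of $\cl X(K)$ is isomorphic over $K_v$ to the image of $x_v$ for all $v\in S$. Then $(x_v)_{v\in S}$ lies in the closure of $X(K)$.
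\end{lem}

\begin{proof}
The fibre of $X\to\cl X$ over this object is a $G$-torsor. It is trivial by Harder's theorem \cite{Har} and Hilbert's theorem 90. We get $x\in X(K)$ with $x_v\in G(K_v)x$ for $v\in S$. Now $G$ satisfies weak approximation: its toric factor is rational, and for the other factor this follows from strong approximation \cite{Pra}.
\end{proof}

\begin{thm}\label{thm finite}
Let $X$ be a homogeneous space of a semisimple simply connected $K$-group, with finite geometric stabilizer of order $n$ prime to $p$. Assume that the outer Galois action on the stabilizer is tamely ramified, which holds for instance if $p>n$. If $q\geq(2n)^{2n^4}$, then $X$ satisfies {\rm(BM)}.
\end{thm}

\begin{proof}
The gerbe $\cl X$ corresponds to a tame extension $\E$, and pullback along $X\to\cl X$ sends $B(\E)$ into $B(X)$. The image of an unobstructed family is thus unobstructed. Apply Theorem \ref{thm main} and Lemma \ref{lem gerbe}.
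\end{proof}

\begin{thm}\label{thm general}
For all $r,n\geq1$ there is a constant $p_0(r,n)$ with the following property. Let $K$ be a global field of characteristic $p\geq p_0(r,n)$ and let $G$ be a connected reductive $K$-group of dimension $\leq r$. Let $X$ be a homogeneous space of $G$ whose geometric stabilizer $H$ is smooth, with $H^\circ$ reductive and $[H:H^\circ]\leq n$. Then $X$ satisfies {\rm(BM)}.
\end{thm}

\begin{rem}
For connected $H$ the Brauer--Manin obstruction is the only one in every characteristic, by \cite{DH}. The use of isogenies onto quasi-trivial tori in the proof below comes from the reductions over number fields in \cite{LA2} and \cite{DLA}. As in \cite{LA1}, we must moreover bound the order of the finite group obtained. For a class that need not be neutral, the bound comes from the existence of local points.
\end{rem}

\begin{proof}
In this proof, \emph{bounded} means bounded in terms of $r$ and $n$, and $p$ is assumed to exceed all the bounded quantities that appear. Fix an unobstructed family $(x_v)$ and a finite set of places $S$. Recall that, by Minkowski's theorem, finite subgroups of $\mathrm{GL}_k(\bb Z)$ have order bounded in terms of $k$.

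\paragraph*{Step 1: changing the ambient group.}
The maximal central torus $Z$ of $G$ is split by a Galois extension $K_1/K$ of bounded degree. The norm map gives a surjection $G^{\mathrm{sc}}\times R_{K_1/K}(Z_{K_1})\to G$. Its kernel is of multiplicative type, and is an extension of a finite group of bounded order by a torus, so it is smooth. After changing $r$ and $n$ by bounded amounts, we may thus assume that $G$ is as in Lemma \ref{lem gerbe}.

Rigidifying $\cl X$ along the derived group of $H^\circ$ and along $H^\circ$ (cf.~\cite[App.~A]{AOV}), we get morphisms of gerbes
\[\cl X\to\cl X_1\to\cl X_0.\]
Here $\cl X_0$ is finite \'etale with band $F=H/H^\circ$. The map $\cl X_1\to\cl X_0$ is a gerbe under a torus $T$ over $\cl X_0$, given by a class $\xi\in H^2(\cl X_0,T)$.

\paragraph*{Step 2: reduction to a finite group of bounded order.}
Let $\cl X_0'\to\cl X_0$ be a connected finite \'etale cover of bounded degree $e$ that splits $T$. It corresponds to an extension of $\gal(K_s/K_2)$ by a subgroup $F'\subset F$, for some finite extension $K_2/K$. We claim that the restriction of $\xi$ to $\cl X_0'$ is killed by $\nu=e!\,|F|^2$.

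Let $\xi'\in\br(\cl X_0')$ be a coordinate of this restriction. In the Hochschild--Serre spectral sequence, the groups $H^2(F',K_s^*)$ and $H^1(K_2,\mathrm{Hom}(F',K_s^*))$ are killed by $|F|$. So $|F|^2\xi'$ comes from some $a\in\br(K_2)$. The class $\xi$ vanishes at the image of $x_v$ in $\cl X_0$, because this image lifts to $\cl X_1$. The fibre of $\cl X_0'$ over this image is an \'etale $K_v$-scheme of degree $e$ that maps onto $\mathrm{Spec}(K_2\otimes_KK_v)$. Hence $a$ is split by an extension of degree $\leq e$ of each completion of $K_2$. Then $e!\,a=0$ by the Hasse principle for $\br(K_2)$, which proves the claim.

Let $P$ be the Weil restriction to $\cl X_0$ of the split torus $T_{\cl X_0'}$. It contains $T$, and the kernel $T'$ of the norm $P\to T$ is a torus. The map $(t,t')\mapsto(tt')^\nu$ gives an exact sequence
\[1\to\mu\to T\times T'\to P\to1,\]
where $\mu$ is finite of bounded order, hence \'etale. By the claim and Shapiro's lemma, $(\xi,0)$ dies in $H^2(\cl X_0,P)$. It thus comes from the class of a $\mu$-gerbe $\cl G\to\cl X_0$. Over $K$, the gerbe $\cl G$ is finite \'etale with band of bounded order. The natural map $\cl G\to\cl X_1\times_{\cl X_0}BT'$ is a torsor under $P$.

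\paragraph*{Step 3: a point of $\cl X_1$.}
Map $X$ to $\cl X_1\times_{\cl X_0}BT'$ by means of the trivial $T'$-torsor, and let $Y\to X$ be the pullback of $\cl G$. Its fibres are torsors under quasi-trivial tori. So $Y(L)\to X(L)$ is onto for every field $L\supset K$, and $K(Y)/K(X)$ is purely transcendental. Unramified Brauer groups are invariant under such extensions, and by purity they consist of classes defined on the whole smooth variety (cf.~\cite[\S6.2]{CTS}). The pullback to $Y$ of a class in $B(\cl G)$ therefore comes from an unramified class on $X$. That class lies in $B(X)$, since $Y(K_v)\to X(K_v)$ is onto.

Consequently, lifts of the $x_v$ to $Y$ give an unobstructed family on $\cl G$. Theorem \ref{thm main} applies to $\cl G$, because $q\geq p$ is large. Projecting to $\cl X_1$, we find $y\in\cl X_1(K)$ that is isomorphic to the image of $x_v$ for all $v\in S$.

\paragraph*{Step 4: the semisimple part.}
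The fibre $\cl Y$ of $\cl X\to\cl X_1$ over $y$ is a gerbe with connected semisimple band, and the $x_v$ for $v\in S$ define local objects of $\cl Y$. By Lemma \ref{lem gerbe}, it is enough to find an object of $\cl Y(K)$ inducing them. We use the following theorem (cf.~\cite{Tha}): over $K$ and over each $K_v$, for a semisimple group $H_1$ with fundamental group $\mu_1$, the coboundary $H^1(\cdot,H_1)\to H^2(\cdot,\mu_1)$ is bijective.

By means of a pinning, the band of $\cl Y$ is represented by a quasi-split group $H_0$, with centre $Z_0$. The gerbe $\cl Y$ differs from $BH_0$ by a class in $H^2(K,Z_0)$, and it is neutral if this class comes from $H^1(K,H_0/Z_0)$ (cf.~\cite[IV.3]{Gir}). This is always the case. Indeed, $H^1(K,H_0/Z_0)$ maps onto $H^2(K,Z_0^{\mathrm{sc}})$, where $Z_0^{\mathrm{sc}}$ is the centre of the simply connected cover. This group maps onto $H^2(K,Z_0)$, since $Z_0^{\mathrm{sc}}$ is \'etale and $K$ has cohomological dimension 2. So $\cl Y\cong BH_1$ for a semisimple $K$-group $H_1$. Finally, $H^2(K,\mu_1)\to\prod_{v\in S}H^2(K_v,\mu_1)$ is onto by Poitou--Tate duality. Hence $H^1(K,H_1)\to\prod_{v\in S}H^1(K_v,H_1)$ is onto, which concludes the proof.
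\end{proof}

\section{Some Galois-theoretic consequences}\label{sec cons}
In this section we assume that $p>n$ and $q\geq(2n)^{2n^4}$. The first consequence is the function field form of the tame approximation property studied in \cite{DLAN}.

\begin{cor}
Let $F$ be a finite \'etale $K$-group of order $n$ and let $S$ be a finite set of places at which $F$ is unramified. Then $H^1(K,F)\to\prod_{v\in S}H^1(K_v,F)$ is surjective.
\end{cor}

\begin{proof}
The extension $\tilde F\rtimes\Gamma$ is a marking of $F\rtimes\Gamma$. It is defined at the level of a field that is unramified over $S$. By Lemma \ref{lem unram}, every local class at $v\in S$ lifts to it. Take the trivial class at the other places and apply Theorem \ref{thm main}.
\end{proof}

An embedding problem is a surjection $E\to\gal(K'/K)$ of finite groups. Its pullback to $\Gamma$ is an extension $\E$. A solution is a lift $\Gamma\to E$, and it is called \emph{proper} if it is surjective.

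\begin{cor}\label{cor embed}
An embedding problem over $K$ with kernel $F$ of order $n$ has a proper solution if and only if it has an unobstructed family of local solutions. In particular, it has a proper solution if it is split. If $F$ is a nonabelian simple group, it has a proper solution if and only if it has a solution over every $K_v$.
\end{cor}

\begin{proof}
The conditions are necessary, and a split problem has a global solution, hence an unobstructed family. Suppose that some family of local solutions lifts to a marking. For each $g\in F$, choose a different place that splits completely in $K'$ and in a field at whose level the marking is defined. Prescribe there the unramified homomorphism sending the Frobenius to $g$. It lifts to the marking by Lemma \ref{lem unram}. Theorem \ref{thm main} then gives a solution whose image meets every conjugacy class of $F$. By Jordan's lemma, this solution is proper. With Proposition \ref{pro descent}, this proves the first two assertions.

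Let now $F$ be nonabelian simple. Its Bogomolov multiplier vanishes (cf.~\cite{Kun}), that is, $H_2(F,\bb Z)$ is generated by the classes of commuting pairs $(g,h)$. The image in $\Lambda$ of such a class is the commutator of $[g]$ and $[h]$, which is trivial. By \eqref{eq five}, we get $U=F\times\bb Z^{c/F}$. Thus $\tilde F=F\times\Lambda_m$, and both factors are stable under $\E$. So $\Lambda_m\rtimes\E$ is a marking, and every local solution lifts to it.
\end{proof}

\begin{rem}
The size of $q$ is used only in step 5 of the proof of Theorem \ref{thm main}. Removing the hypothesis on $q$ would, as in Corollary \ref{cor embed}, realize every group of order prime to $p$ as a Galois group over $\bb F_p(t)$. For arbitrary $q$ one still has the following. Let $X$ satisfy the other hypotheses of Theorem \ref{thm finite} and have an unobstructed family. A marking with local sections everywhere remains one after any extension of constants. Hence $X$ has a point over $K\bb F_{q^f}$ for every $f$ with $q^f\geq(2n)^{2n^4}$, and in particular it has a zero-cycle of degree 1.
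\end{rem}

\end{document}
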